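\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{\roman{enumi})}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\RZ}{\mathrm{RZ}}
\newcommand{\LT}{\mathrm{LT}}
\newcommand{\Div}{\mathrm{Div}^1}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
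\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\JL}{JL}

\title{Arthur parameters and $\ell$-adic cohomology of Rapoport-Zink towers
for unitary and odd orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the individual $\ell$-adic cohomology groups of the basic Rapoport-Zink towers
of type $\mathrm{U}(1,n-1)$ and $\SO(2,2n-1)$, in every dimension and at every level.
We prove that the degree and the Weil group action of any irreducible constituent determine
a representation $\tau\boxtimes S_a\boxtimes S_b$ of Arthur type, and that its infinitesimal character
is contained in that of the constituent.
\end{abstract}

\section{Introduction}
A basic Rapoport-Zink tower, or more generally a basic local Shimura variety
(\cite{RZ}, \cite{RV}, \cite{SW}), is a tower of smooth rigid spaces on which
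a $p$-adic group $G$ and an inner form $J$ of $G$ act.
Its compactly supported $\ell$-adic cohomology groups $H^i_\RZ$ are representations
of $G\times J\times W_E$, where $E$ is the reflex field.
The conjecture of Kottwitz relates the alternating sum of these groups to the local Langlands correspondence.

The alternating sum forgets the degree in which a representation occurs.
For global Shimura varieties the degree is governed by the second $\mathrm{SL}_2$ of an Arthur parameter
(\cite{Ar89}), and one would like a local counterpart of this principle.
For the Lubin-Tate and Drinfeld towers, every $H^i_\RZ$ is known by the work of Boyer \cite{Bo}; see also \cite{Da}.
For other groups most results concern either the alternating sum or supercuspidal $L$-parameters.
Mieda \cite{Mi1} computed the alternating sum for $\GSp_4$ on elliptic elements by a Lefschetz formula,
and Hansen, Kaletha and Weinstein \cite{HKW} did so for all groups.
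At supercuspidal parameters, the Weil group action and the concentration in the middle degree are known
for many classical groups (\cite{BN}, \cite{Han}, \cite{Ham1}, \cite{BHN}, \cite{Pe}).
Outside the middle degree, Ito and Mieda found by global methods that the supercuspidal part
for $\GSp_4$ and $\mathrm{GU}(1,2)$ involves non-tempered Arthur packets
(see \cite{IM} and the announcements \cite{It}, \cite{Mi3}).

In this paper we prove the local principle for the whole cohomology of two infinite families of towers.
Let $F$ be any finite extension of $\Q_p$. Let $V$ be either a hermitian space for a quadratic extension $E/F$,
with $G=\mathrm{U}(V)$, or a quadratic space of odd dimension over $E=F$, with $G=\SO(V)$.
We consider the basic tower whose flag variety is $\mathbb{P}(V)$ in the first case and the quadric
in $\mathbb{P}(V)$ in the second, and we write $d$ for its dimension.
For $\SO_5=\mathrm{PGSp}_4$ and $F=\Q_p$ this is the tower of \cite{Mi1} modulo the center.
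The $L$-parameter $\phi$ of an irreducible representation $\pi$ of $G$ or $J$ is a conjugate self-dual
representation of $W_E\times \mathrm{SL}_2$ of dimension $d+1$ and sign $(-1)^d$.
Its infinitesimal character is the representation
$\lambda(\pi)\colon w\mapsto\phi(w,\mathrm{diag}(|w|^{1/2},|w|^{-1/2}))$ of $W_E$.
Let $S_a$ be the irreducible representation of $\mathrm{SL}_2$ of dimension $a$.

\begin{thm}[Proposition \ref{prop:shape}, Theorem \ref{thm:main}]\label{thm:intro}
Let $b$ be an integer and $\pi\boxtimes\rho\boxtimes\sigma$ an irreducible subquotient of the
$G\times J\times W_E$-representation $H_\RZ^{d+b-1}(d/2)$.
Then $b\ge1$, and there are an integer $a\ge 1$ and an irreducible conjugate self-dual
representation $\tau$ of $W_E$ with the following properties.
\begin{enumerate}
\item $\sigma=\tau\bigl(\frac{a-b}{2}\bigr)$.
\item The representation $\tau\boxtimes S_a\boxtimes S_b$ of $W_E\times\mathrm{SL}_2\times\mathrm{SL}_2$
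has sign $(-1)^d$.
\item $\lambda(\pi)=\lambda(\rho)^\vee$ contains the infinitesimal character of
$\tau\boxtimes S_a\boxtimes S_b$, that is,
\[
\lambda(\pi)\supset\bigoplus_{u=1}^{a}\bigoplus_{v=1}^{b}\tau\Bigl(\frac{a+b}{2}+1-u-v\Bigr).
\]
\end{enumerate}
\end{thm}

Thus the degree gives the Arthur $\mathrm{SL}_2$, and the difference between the degree and the Frobenius weight
gives the Deligne $\mathrm{SL}_2$. Nothing is assumed on $\pi$, $\rho$, the level or $p$;
in particular $\pi$ need not be unitary. Every triple $(\tau,a,b)$ permitted by ii) occurs for a suitable $V$
(Remark \ref{rem:sharp}). Comparing dimensions in iii), we get $ab\dim\tau\le d+1$, and hence the following.

\begin{cor}\label{cor:intro}
We have $H^i_\RZ=0$ for $i<d$. For $i\ge d$, the Frobenius weights $w$ on $H^i_\RZ$ satisfy
\[
i+1-\frac{d+1}{i-d+1}\le w\le i .
\]
In particular, $H^i_\RZ$ is pure of weight $i$ if $i\ge 3d/2$.
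\end{cor}

For $\SO_5$, the theorem says that $H^5_\RZ=0$ and that $H^4_\RZ$ involves only infinitesimal characters
containing some $\tau\boxtimes S_1\boxtimes S_2$, in agreement with \cite{Mi3}.
In larger dimension, triples with $a\ge2$ and $b\ge2$ appear. They are the main case of the proof.

We argue by induction on the dimension, using two exact triangles for the Jacquet modules of the cohomology.
The first expresses a Jacquet module for $G$ through a smaller tower and the Lubin-Tate tower.
It is modeled on Kudla's filtration of the Weil representation \cite{Ku}.
The second takes a Jacquet module for $J$ as well, and involves the monodromy and Lefschetz operators
of the smaller tower. Its geometry is that of a Zastava space of degree one (cf.\ \cite{BFGM}).

These triangles give i) and ii) fairly directly, but they lose too much for iii), because most of their terms cancel.
We get around this in two steps. First, in a smallest counterexample both $\pi$ and $\rho$ are described
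by Young diagrams. Second, we place the counterexample in a \emph{larger} tower, where it has to cancel,
and this produces a smaller one. One family of rectangular diagrams resists this argument.
We exclude it by showing that the cohomology complex has large depth over the Bernstein center.

Besides Boyer's theorem and the theory of Fargues and Scholze \cite{FS}, we use the Lefschetz formula of \cite{HKW},
the local Langlands correspondence for $G$ and $J$ (\cite{Ar}, \cite{Mok}, \cite{KMSW}, \cite{Is}, \cite{Moe}),
and its compatibility with \cite{FS}, proved in \cite{DHKZ}.
Like those works, ours inherits the dependence of the endoscopic classification on the twisted weighted
fundamental lemma. We do not use the categorical Langlands conjecture, in which Arthur parameters
are also expected to play a role (see \cite[\S1.2]{BK}).

The paper is organized as follows. Section \ref{sec:rep} fixes notation on representations and
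studies those described by Young diagrams. Section \ref{sec:tower} introduces the tower.
The two triangles are constructed in Section \ref{sec:jacquet}.
Section \ref{sec:cusp} treats supercuspidal $\rho$, which starts the induction, and
Section \ref{sec:induction} proves parts i) and ii) of the theorem.
The depth argument is given in Section \ref{sec:depth}, and Section \ref{sec:main} completes the proof.

\bigbreak
\noindent{\bfseries Notation}

We fix a prime $\ell\ne p$ and identify $\overline{\Q}_\ell$ with $\mathbb{C}$.
Let $c$ generate $\mathrm{Gal}(E/F)$. For a representation $\sigma$ of $W_E$ or $\GL_k(E)$,
we write $\sigma(x)$ for its twist by $|\cdot|_E^x$ and put $\sigma^*=(\sigma^c)^\vee$.
We say that $\sigma$ is self-dual if $\sigma^*\cong\sigma$.
Uniformizers correspond to geometric Frobenius elements, so that $(1)$ is the Tate twist.
Parabolic induction and Jacquet functors are normalized. For real $y$ we put $y_+=\max(y,0)$.

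\section{Notation on representations of classical groups}\label{sec:rep}
\subsection{Words and Hecke algebras}
A \emph{letter} is an irreducible smooth representation of $W_E$.
We also regard a letter of dimension $k$ as a supercuspidal representation of $\GL_k(E)$.
The smooth representations of $W_E$ decompose into blocks, one for each class of letters under unramified twist.
Each block is the category of modules over a Laurent polynomial ring, which we identify with the Bernstein center of the
corresponding block of $\GL_k(E)$. We include these rings when we speak of the Bernstein center of
a product such as $G\times J\times W_E$.

We often use the following consequence of the Artin-Rees lemma over the center.
An irreducible subquotient of a Jacquet module, or of a parabolic induction, of a smooth representation $Y$
comes from an irreducible subquotient of $Y$.

Let $W\subset V$ be an isotropic subspace of dimension $k$. Its stabilizer $P$ has unipotent radical $U$ and
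Levi quotient $\GL(W)\times G_1$, where $G_1$ is the group of $V_1=W^\perp/W$.
Its modulus character is $\delta_P=|\det|_E^{d+1-k}$. We write $r_k$ for the Jacquet functor
and $\sigma\rtimes\pi_1$ for an induced representation.

An irreducible $\pi$ embeds in some $\sigma_1\times\dots\times\sigma_n\rtimes\pi_c$,
with letters $\sigma_j$ and $\pi_c$ supercuspidal. We call $\pi_c$ the \emph{core} and $n$ the \emph{rank} of $\pi$.
We have $\lambda(\pi)=\lambda(\pi_c)+\sum_j(\sigma_j+\sigma_j^*)$.
A \emph{word} of $\pi$ is a sequence of letters $(\sigma_1,\dots,\sigma_n)$ such that
$\sigma_1\boxtimes\dots\boxtimes\sigma_n\boxtimes\pi_c$ occurs in a Jacquet module of $\pi$.
When a self-dual letter $\tau$ is fixed, we abbreviate $\tau(y)$ to $y$ in words.
The following facts are due to M\oe glin (\cite{Moe}, \cite{MT}; see also \cite{AMS}).

\begin{thm}\label{thm:moeglin}
Let $\pi_c$ be supercuspidal and $\tau$ a self-dual letter.
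\begin{enumerate}
\item There is $\alpha=\alpha(\tau,\pi_c)\in\frac12\Z_{\ge0}$ such that, for real $y$,
$\tau(y)\rtimes\pi_c$ is reducible if and only if $y=\pm\alpha$.
It is an integer if and only if $\tau$ has sign $(-1)^d$.
\item The $L$-parameter of $\pi_c$ is $\bigoplus_\tau\tau\boxtimes(S_{2\alpha-1}\oplus S_{2\alpha-3}\oplus\cdots)$.
Thus $\tau(y)$, for $y\in\alpha+\Z$, has multiplicity $(\alpha-|y|)_+$ in $\lambda(\pi_c)$.
\item Let $\alpha\ge3/2$. Change the character of the component group attached to $\pi_c$ at the summand
$\tau\boxtimes S_{2\alpha-1}$ only. The resulting discrete series has a word beginning with $\alpha-1$.
\end{enumerate}
\end{thm}

By i), words obey the \emph{flip rule}: if $(\dots,y)$ is a word of $\pi$ and $y\ne\pm\alpha$, then so is $(\dots,-y)$.

Let $\HH_n(\alpha)$ be the graded Hecke algebra of type $B_n$. It is generated by the Weyl group, with simple reflections
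$s_1,\dots,s_n$, and commuting elements $\epsilon_1,\dots,\epsilon_n$, subject to
\[
s_j\epsilon_{j+1}-\epsilon_js_j=1\quad(j<n),\qquad s_n\epsilon_n+\epsilon_ns_n=-2\alpha,
\]
where each reflection commutes with the variables that it fixes.
The representations of finite length with core $\pi_c$ and $n$ letters $\tau(y)$, $y$ real, form a category equivalent
to that of finite-dimensional $\HH_n(\alpha)$-modules with real weights.
Jacquet functors correspond to restriction, and words to weights (\cite{He}, \cite{Lu}, \cite{AMS}).

\begin{lem}\label{lem:small}
Let $\alpha\neq0$, and let $M\ne0$ be a finite-dimensional $\HH_n(\alpha)$-module.
\begin{enumerate}
\item If $\epsilon_n$ is semisimple on $M$, it does not have the eigenvalue $0$.
\item If the only eigenvalue of $\epsilon_n$ is $y=\pm\alpha$, then $\epsilon_n=y$ and $s_n=\mp1$.
If moreover $n\ge2$, then $y$ is not an eigenvalue of $\epsilon_{n-1}$.
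\item Let $n=2$ and let $\epsilon_1,\epsilon_2$ be semisimple. If all weights are among $(0,\pm1)$, then $\alpha=1$
and $M$ is a direct sum of copies of the two characters $M_\pm$ with weight $(0,\pm1)$ and $s_2=\mp1$.
If all weights are among $(\pm\alpha,\mp\alpha)$, then $\alpha=1/2$.
\end{enumerate}
\end{lem}

\begin{proof}
i) If $\epsilon_nv=0$, then $\epsilon_ns_nv=-2\alpha v$.

ii) The equation $s\epsilon_n+\epsilon_ns=-2\alpha$ has the unique solution $s=-\alpha\epsilon_n^{-1}$.
Hence $\epsilon_n^2=\alpha^2$, so $\epsilon_n=y$ and $\epsilon_{n-1}=y-s_{n-1}$.

iii) Since $(s_1s_2)^4=1$, the eigenvalues of $g=s_1s_2+s_2s_1$ lie in $\{0,\pm2\}$.
In the first case $\epsilon_1=0$, so $\epsilon_2=s_1$ and $g=-2\alpha$. Hence $\alpha=1$ and $s_2=-s_1$.
In the second case $s_2$ commutes with $\epsilon_2=-\epsilon_1$, so $\epsilon_2=-\alpha s_2$ and $\alpha g=-1$.
\end{proof}

\subsection{Rigid representations}
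\begin{defn}
Let $\sigma$ be a letter of dimension $k$. An irreducible non-supercuspidal $\pi$ is \emph{$\sigma$-rigid}
if all its words begin with $\sigma$ and the center of $\GL_k(E)$ acts on $r_k\pi$ by scalars.
\end{defn}

These representations resemble the one-$W$-type modules of \cite{BMo}.
In the next proposition, the box in row $i$ and column $j$ of a Young diagram has \emph{content} $x+j-i$.

\begin{prop}\label{prop:rigid}
Let $\pi$ be $\tau(x)$-rigid, where $\tau$ is self-dual, $\alpha=\alpha(\tau,\pi_c)$ and $x\in\alpha+\Z$.
For $y\in\alpha+\Z$, let $m(y)$ be the multiplicity of $\tau(y)$ in $\lambda(\pi)$.
\begin{enumerate}
\item There is a set of Young diagrams, the \emph{diagrams of $\pi$}, such that the words of $\pi$ are
the sequences of contents of all their standard tableaux.
\item There are $A,B\in\alpha+\Z$ with $0\le A\le B$ and $B>\max(\alpha,|x|)$ such that
\[
m(y)=(A-|y|)_++(B-|y|)_+-(|x|-|y|)_+ .
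\]
In particular $m(B-1)$ is $1$ if $A<B$, and $2$ if $A=B$.
\item If $A=B$, then $|x|=\alpha$ and every word ends with $-x$.
\end{enumerate}
\end{prop}

\begin{proof}
i) The first letter of a word lying outside $\tau(x+\Z)$ could be moved to the front, so there is none.
Thus $\pi$ is an $\HH_n(\alpha)$-module with $\epsilon_1=x$. The $\epsilon_j-x$ then act as the Jucys-Murphy elements of
the symmetric group. This gives i), and shows that the $\epsilon_j$ are semisimple.

Consecutive contents in a tableau are distinct. So Lemma \ref{lem:small}, applied to the last two variables, gives:
\begin{itemize}
\item[$(*)$] no word ends with $0$ if $\alpha\ne0$, with $(0,\pm1)$ if $\alpha>1$, or with $(\alpha,-\alpha)$ if $\alpha\ge1$.
\end{itemize}

ii) Encode a diagram $\mu$ of $\pi$ by the set $T=\{x+\mu_i-i+\frac12\mid i\ge1\}$.
It has a removable box of content $y$ if and only if $y+\frac12\in T$ and $y-\frac12\notin T$,
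and an addable one if and only if the reverse holds.
The number of boxes of content $y$ is $\#\{q\in T\mid q>y\}-(x-y)_+$.
For positive $q\in x+\frac12+\Z$, put
\[
l(q)=1+\mathbf{1}_T(q)-\mathbf{1}_T(-q),\qquad f(q)=l(q)+\mathbf{1}_{q<\alpha}.
\]
Counting the boxes of contents $\pm y$ and adding the core, we find
\begin{equation}\label{eq:slope}
m(q-\tfrac12)-m(q+\tfrac12)=f(q)-\mathbf{1}_{q<|x|}.
\end{equation}

The function $f$ is non-increasing. Indeed, for $y\ge1$ the difference $l(y+\frac12)-l(y-\frac12)$ is the number of
removable boxes minus the number of addable boxes with contents $\pm y$.
If $y\ne\alpha$, it is at most $0$ by the flip rule. If $y=\alpha$, it is at most $1$ by $(*)$.

No box with $|y|\le\frac12$ and $|y|<\alpha$ is removable. For $y=0$ this is $(*)$. For $y=\pm\frac12$ the flip rule
would give a diagram with addable boxes of the adjacent contents $\pm\frac12$, which is impossible.
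It follows that $l(q)\le1$ at the smallest $q$, if this $q$ is less than $\alpha$. Hence $f\le2$ everywhere, and
$f=\mathbf{1}_{q<A}+\mathbf{1}_{q<B}$ with $B\ge\alpha$.
Summing \eqref{eq:slope} gives the formula for $m$, and $m(x)>0$ gives $B>|x|$.

Next we show that no diagram of $\pi$ has a removable box with $|y|<\alpha$. Otherwise take one with $|y|$ least,
so that $|y|\ge1$. By the flip rule we have $l(|y|\pm\frac12)=1$, and there are two diagrams of $\pi$,
one with $\pm(|y|-\frac12)\in T$ and one with $\pm(|y|-\frac12)\notin T$, which agree between these two points.
If $|y|\ge2$, then $l(|y|-\frac32)=1$ because $f$ is non-increasing and at most $2$.
So, for $|y|\ge\frac32$, one of the two diagrams has a removable box of content $\pm(|y|-1)$, a contradiction.
If $|y|=1$, the second diagram gives a word ending with $(0,1)$, contrary to $(*)$.

Therefore $T\cap(-\alpha,\alpha)$ is an initial segment of the lattice points of $(-\alpha,\alpha)$.
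If $B=\alpha$, then $l(q)=0$ for $q>\alpha$, so $T$ is a half-line and $\mu$ is empty. Hence $B>\alpha$.

iii) If $A=B$, then $l$ equals $1$ on $(0,\alpha)$, $2$ on $(\alpha,B)$ and $0$ beyond $B$.
So $T$ contains all or none of the $2\alpha$ lattice points of $(-\alpha,\alpha)$.
Now $x$ is the sum of $\mathbf{1}_T(q)-\frac12$ over a large symmetric interval, so $x=\alpha$ or $x=-\alpha$ accordingly.
In either case the only removable box has content $-x$.
\end{proof}

\section{Rapoport-Zink towers for unitary and odd orthogonal groups}\label{sec:tower}
\subsection{Definition of the tower}
Put $N=\dim V$ in the unitary case and $N=\dim V-1$ in the orthogonal case, so that $d=N-1$.
If $N\ge1$, let $V'$ be the other space of the same dimension (and of the same discriminant, in the orthogonal case),
and let $J$ be its group. In the orthogonal case all spaces and bundles are oriented, and isometries preserve the orientation.

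We work over $\overline{\mathbb{F}}_p$ with the Fargues-Fontaine curve of $E$ and its space $\Div$ of divisors of degree one.
For $z\in\Div$, let $\bar z=c(z)$, and let $\varpi$ be a local equation of $z$.
A \emph{modification with leg $z$} of hermitian or quadratic bundles is an isometry
$\theta\colon\E\dashrightarrow\E'$ away from $z\cup\bar z$ of the following form.
Locally at $z$ there is a basis $e_1,\dots,e_n$ of $\E$ such that $\E'$ is spanned by
\[
\varpi e_1,e_2,\dots,e_n\quad\text{(unitary case)},\qquad
\varpi e_1,e_2,\dots,e_{n-1},\varpi^{-1}e_n\quad\text{(orthogonal case)}.
\]
In the second case $e_1,e_n$ is a hyperbolic pair orthogonal to the other vectors.
A modification is determined by $\E$ and the hyperplane $H=\langle e_2,\dots,e_n\rangle$ of the fiber $\E_z$.
It is also determined by $\E'$ and the line $L=\langle\varpi e_1\rangle\subset\E'_z$.

Let $\M=\M(V,V')\to\Div$ be the space of modifications $V\otimes\OO\dashrightarrow V'\otimes\OO$.
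This is the tower at infinite level, with its Weil descent datum (\cite[Lectures 23, 24]{SW}). We put
\[
K=R\Gamma_c(\M/\Div,\overline{\Q}_\ell)[d](d/2),\qquad\text{so that}\quad H^i(K)=H^{d+i}_\RZ(d/2).
\]
If $N=0$ we put $K=0$.

We use the six operations for Berkovich motives (\cite{Sch1}, \cite{Sch2}), after extending scalars along the
$\ell$-adic realization of motives over $\overline{\mathbb{F}}_p$. On $\mathrm{Bun}_G$ this recovers the category of \cite{FS}.
Sheaves on $\Div$ are complexes of Weil-Deligne representations $Y$, and
$R\Gamma(\Div,Y)$ is the $W_E$-cohomology of the fiber of the monodromy $Y\to Y(-1)$.
In particular $K$ is a complex of smooth representations of $G\times J\times W_E$. It has two operators
\[
\mathsf{N}\colon K\to K(-1),\qquad \xi\colon K\to K(1)[2],
\]
the monodromy and the first Chern class of $L$.
Each Bernstein component of $H^i(K)$ is finitely generated (\cite[\S IX.3]{FS}).

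Two rules will be used without comment. If $P$ acts on $Y$ and $U$ acts freely, then the Jacquet module of
$R\Gamma_c(Y)$ is $\delta_P^{1/2}\otimes R\Gamma_c(U\backslash Y)$.
An affine bundle, or a torsor under a Banach-Colmez space of positive slopes, has invertible relative cohomology
on which translations act trivially.

There are two symmetries. The map $\theta\mapsto\theta^{-1}$ identifies $\M(V,V')$ with $\M(V',V)$ and replaces
$z$ by $\bar z$. It sends a constituent $\pi\boxtimes\rho\boxtimes\sigma$ to $\rho\boxtimes\pi\boxtimes\sigma^c$.
In the unitary case, conjugation by conjugate-linear isometries of $V$ and $V'$ sends
$\pi\boxtimes\rho\boxtimes\sigma$ to $\pi^\vee\boxtimes\rho^\vee\boxtimes\sigma^c$ (\cite[Chapter 4]{MVW}).
In the orthogonal case these two representations are isomorphic.

\subsection{The Lubin-Tate tower}
Let $\LT_k\to\Div$ be the space of injections $\OO(-1/k)\to\OO^k$, the leg being the zero of the determinant.
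Put $D=\mathrm{End}\,\OO(-1/k)$ and $\mathsf{L}=R\Gamma_c(\LT_k/\Div)[k-1](\frac{k-1}2)$.
The irreducible representations $\JL(\Delta)$ of $D^\times$ are indexed by the segments
$\Delta=[u,v]=\{\tau(u),\tau(u+1),\dots,\tau(v)\}$ of total dimension $k$, where $\tau$ is any letter.
For $x\in[u,v]$, let $h_x(\Delta)$ be the irreducible representation of $\GL_k(E)$ whose words are the orderings of $\Delta$
that begin with $x$ and in which every initial part is a segment. Thus $h_v(\Delta)$ is essentially square-integrable.

\begin{thm}[\cite{HT}, \cite{Bo}, \cite{Da}]\label{thm:LT}
We have $H^i(\mathsf{L})\otimes_{D^\times}\JL(\Delta)=h_{v-i}(\Delta)\boxtimes\tau(v-i)$ for $0\le i\le v-u$,
and this space vanishes for other $i$.
\end{thm}

The decomposition of $\LT_k$ by the valuation of the determinant has three standard consequences.
Each $H^i(\mathsf{L})$ is projective over $D^\times$.
The complex $|\det|^e\otimes\mathsf{L}(e)$ differs from $\mathsf{L}$ by a character of $D^\times$.
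Finally, on a supercuspidal block of $\GL_k(E)$ with center $Z$, the complex $\mathsf{L}$ is the tensor product over $Z$
of the universal unramified twists of $\sigma$, $\JL(\sigma)^\vee$ and $\sigma$, placed in degree $0$.

\section{Jacquet modules of the cohomology}\label{sec:jacquet}
Fix an isotropic subspace $W\subset V$ of dimension $k$, and one $W'\subset V'$ of the same dimension if it exists.
Let $P'$, $U'$, $V'_1$, $J_1$ and $r'_k$ be attached to $W'$. Let $\M_1$ and $K_1$ be attached to $(V_1,V_1')$.
Terms involving subspaces that do not exist are zero.

\subsection{Jacquet modules for $G$}
\begin{prop}\label{prop:first}
There is an exact triangle of $\GL(W)\times G_1\times J\times W_E$-complexes
\[
C\longrightarrow r_kK\longrightarrow I,\qquad I=\Ind_{P'}^J\bigl(C_c^\infty(\Isom(W,W'))\otimes K_1\bigr).
\]
There is a complex $Q$ of $D^\times\times G_1\times J$-representations such that $C$ and
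$\mathsf{L}\otimes^{\mathbb{L}}_{D^\times}Q$ have the same $\GL(W)$-supercuspidal part and the same $J$-supercuspidal part.
In particular, on the $\GL(W)$-supercuspidal part of $H^i(C)$ the Bernstein centers of $\GL(W)$ and $W_E$ act in the same way.
\end{prop}

\begin{proof}
At a geometric point of $\M$, let $\W\subset V'\otimes\OO$ be the subbundle that is generically $\theta(W\otimes\OO)$.
Its degree is $-1$ if $W_z\not\subset H$. Otherwise it is $0$ or $1$, and $1$ is excluded by semistability.

On the closed locus $W_z\subset H$, the map $\theta$ therefore sends $W$ to a rational subspace of $V'$.
So this locus fibers over $J/P'$. The fiber at $W'$ maps to $\Isom(W,W')\times\M_1$.
To lift a point of the target, we first choose $L\subset W_z'^\perp$ over the line $L_1\subset V'_{1,z}$.
These choices form an affine space of dimension $k$.
The resulting bundle is filtered with trivialized graded pieces, and its compatible trivializations form a $U$-torsor.
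The group $U'$ acts on the affine space by translations. Since $\dim\M_1=d-2k$ and $\delta_P=\delta_{P'}$,
the closed locus contributes $I$.

Let $C$ be the contribution of the open locus. There $\theta^{-1}$ gives an injection
$\gamma\colon\W\to W\otimes\OO$ with cokernel of length one at $z$, and an isometry
$\beta\colon\W^\perp/\W\cong V_1\otimes\OO$. We recover $L$ as the kernel of $\gamma_z$.
So the quotient of the open locus by $U$ is the space of all triples $(\W,\beta,\gamma)$,
with $\W\subset V'\otimes\OO$ an isotropic subbundle.
Stratify it by $W_0=\gamma(H^0(\W))\subsetneq W$. We have $\W\cong(W_0\otimes\OO)\oplus\OO(-1/j)$ with $j=\dim W/W_0$.

Let $W_0\ne0$. The group $\Hom(W/W_0,W_0)$ acts on $\gamma$ by translations in the positive Banach-Colmez space
$\Hom(\OO(-1/j),W_0\otimes\OO)$, so it acts trivially on the cohomology of the stratum.
The strata with given $\dim W_0$ thus contribute a complex that is parabolically induced for $\GL(W)$.
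The same triviality shows that the $U$-coinvariants of the corresponding locus of $\M$ factor through
its Jacquet module for $W_0$. That locus lies in $\{W_{0,z}\subset H\}$ and is pulled back from the smaller tower.
By the previous paragraphs, applied to $W_0$, its contribution is also parabolically induced for $J$.

The stratum $W_0=0$ is
\[
\mathcal{Z}=\LT_k\times^{D^\times}\mathcal{Y},
\]
where $\mathcal{Y}$ classifies isotropic subbundles $\OO(-1/k)\hookrightarrow V'\otimes\OO$ together with $\beta$.
The space $\mathcal{Y}$ does not involve the leg, so $W_E$ acts trivially on its cohomology.
Put $e=(d+1-k)/2$. The contribution of $\mathcal{Z}$ is
$(|\det|^e\otimes\mathsf{L}(e))\otimes^{\mathbb{L}}_{D^\times}R\Gamma_c(\mathcal{Y})[2e]$, which has the required form.
\end{proof}

\subsection{Jacquet modules for $G\times J$}
Let $Y$ be a representation of $W_E$ in a block of $k$-dimensional letters, with center $Z$ and
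universal supercuspidal representation $\boldsymbol{\sigma}$.
We put $\langle Y\rangle=\boldsymbol{\sigma}\otimes_Z\boldsymbol{\sigma}^c\otimes_ZY$,
a representation of $\GL(W)\times\GL(W')\times W_E$. On the other blocks we put $\langle Y\rangle=0$.
This functor is exact, and $\langle\sigma\rangle=\sigma\boxtimes\sigma^c\boxtimes\sigma$.

\begin{prop}\label{prop:second}
On the $\GL(W)\times\GL(W')$-supercuspidal part there is an exact triangle
\[
\langle R\rangle\longrightarrow r'_kC\longrightarrow X,\qquad
X=\Ind_{P_1}^{G_1}\bigl(C_c^\infty(\Isom(W_1,W'))\otimes C_1\bigr).
\]
Here $P_1$ is the stabilizer of an isotropic $W_1\subset V_1$ of dimension $k$, and $C_1$ is the complex $C$ of the tower $\M_1$.
The complex $R$ has a filtration whose graded pieces are, from the subobject to the quotient,
\[
K_1[-1],\qquad K_1(1)\oplus K_1(-1)[-2],\qquad K_1[-1].
\]
Up to sign, the connecting maps on cohomology are $(\xi,\mathsf{N})$ from the third piece to the second,
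and $(\mathsf{N},\xi)$ from the second to the first.
\end{prop}

\begin{proof}
We have to compute the $U'$-coinvariants of $R\Gamma_c(\mathcal{Z})$.
Put $\overline{W}=V'/W'^\perp$ and let $f\colon\W\to\overline{W}\otimes\OO$ be the projection.
A quotient of $\W\cong\OO(-1/k)$ of smaller rank has degree at least $0$. So if $f$ is not injective, its image is a constant subbundle.
Stratify $\mathcal{Z}$ by the largest rational subspace $W'_0\subset W'$ orthogonal to $\W$.
The open stratum $W'_0=0$ is the locus where $f$ is injective.

\smallskip
\emph{The closed stratum $W'_0=W'$.}
Here $L\subset\W_z$ is orthogonal to $W'$. By the proof of Proposition \ref{prop:first}, with $V$ and $V'$ exchanged,
$W''=\theta^{-1}(W')$ is a rational subspace of $V$ contained in $H$.
It is orthogonal to $W$, and it meets $W$ trivially because $W_0=0$.
The locus where $W''$ is rational contributes $\Ind_{P''}^G(C_c^\infty(\Isom(W'',W'))\otimes K_1)$ to $r'_kK$,
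where $P''$ is the stabilizer of $W''$.
Our stratum is cut out from it by restricting to the single $P$-orbit in $G/P''$ just described,
and to the open part of $\M_1$ on which $W_0=0$.
The formula for the contribution of one orbit to a Jacquet module (\cite[Theorem 5.2]{BZ}) gives $X$.

\smallskip
\emph{The strata $0\ne W'_0\ne W'$.}
Put $V_2'=W_0'^\perp/W'_0$, and let $\mathcal{A}$ be the saturation of $\W+W'_0\otimes\OO$.
As $\mathcal{A}/\W$ embeds in $V_1\otimes\OO$, we have $\deg\mathcal{A}\le-1$.
It follows that $\W$ maps isomorphically onto a subbundle $\W_2\subset V_2'\otimes\OO$,
and that $\beta$ embeds $W'_0$ in $V_1$.
Fix $\W_2$, this embedding, the induced trivialization of $\W_2^\perp/\W_2$, and $\gamma$.
The unipotent radical $U'_0$ of the stabilizer of $W'_0$ acts on the space $\mathcal{F}$ of points with these data.
Let $Z_0\subset U'_0$ be the subgroup acting trivially on $W_0'^\perp$.
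After choosing splittings, the restriction of $\beta$ to $(W'_0\otimes\OO)\oplus\W_2^\perp$ identifies
\[
Z_0\backslash\mathcal{F}=\Hom(\W_2^\perp,W'_0\otimes\OO).
\]
The group $U'_0/Z_0=\Hom(V_2',W'_0)$ acts by translations.
The bundle $\W_2^\perp$ has slopes at most $0$, so this space is an extension of $\Hom(H^0(\W_2^\perp),W'_0)$
by a positive Banach-Colmez space.
By maximality of $W'_0$, the spaces $H^0(\W_2^\perp)$ and $W'/W'_0$ meet trivially.
Hence $U'\cap U'_0$, which corresponds to the homomorphisms vanishing on $W'/W'_0$, permutes the components transitively.
So $U'_0$ acts trivially on the $(U'\cap U'_0)$-coinvariants of the cohomology.
As $U'_0$ maps onto the unipotent radical of the stabilizer of $W'_0$ in $\GL(W')$,
these strata have no $\GL(W')$-supercuspidal part.

\smallskip
\emph{The open stratum.}
The determinant of $f$ vanishes at one point $z'\in\Div$.
Fix a decomposition $V'=W'\oplus V_1'\oplus\overline{W}$.
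Away from $z'\cup\bar z'$ we have $\W=u(\overline{W}\otimes\OO)$ for a unique section $u$ of the algebraic group $U'$.
Since $H^1(\OO)$ vanishes locally, such sections modulo $U'$ are the same as their polar parts at $z'$.
Choose a local basis $w_1,\dots,w_k$ of $\overline{W}\otimes\OO$ such that $f(\W)$ is spanned by $\varpi w_1,w_2,\dots,w_k$,
where $\varpi$ is now an equation of $z'$.
After multiplying $u$ on the left by an integral section, $\W$ is spanned at $z'$ by $w_2,\dots,w_k$ and
\[
\varpi w_1+v\quad\text{(unitary case)},\qquad
\varpi w_1+v-\tfrac{(v,v)}{2\varpi}\,w_1'\quad\text{(orthogonal case)}.
\]
Here $v$ is a local section of $V_1'\otimes\OO$, and $w'_1$ is the first vector of the dual basis of $W'\otimes\OO$.
In the unitary case this normalization uses that $f$ is invertible at $\bar z'$; in the orthogonal case it uses that $\W$ is isotropic.
These vectors span a subbundle if and only if $v(z')$ is non-zero and, in the orthogonal case, isotropic.
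The polar part of $u$ is determined by $v(z')$.
The same formulas show that $\W^\perp/\W\dashrightarrow V_1'\otimes\OO$ is the modification with leg $z'$ and line
$L_1=\langle v(z')\rangle$. So $\beta$ is a point of $\M_1$, and the quotient of the stratum by $U'$ is a $\mathbb{G}_m$-torsor over
\[
\LT_k\times^{D^\times}\bigl(\LT_k\times_{\Div}\M_1\bigr).
\]
The three factors record $\gamma$, $f$ and $\beta$. The line bundle of the torsor is the tensor product of $L_1$
and a line bundle on the second $\LT_k$.

The torsor has cohomology $\overline{\Q}_\ell(-j)[-1-j]$ for $j=0,1$.
The character $\delta_{P'}^{1/2}$ is $|\det|^{-e}$ on $\GL(\overline{W})$, where $e=(d+1-k)/2$.
Collecting shifts and twists, we see that the stratum contributes an extension of the two complexes
\[
\bigl(|\det|^{e}\otimes\mathsf{L}(e)\bigr)\otimes^{\mathbb{L}}_{D^\times}
R\Gamma\bigl(\Div,\ |\det|^{-e}\otimes\mathsf{L}(-e)\otimes K_1(1-j)\bigr)[1-j],\qquad j=0,1.
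\]
The twists by $e$ and $-e$ cancel. On a supercuspidal block, the letter $\sigma$ of the first $\mathsf{L}$
is paired with the letter $\sigma^\vee$ of the second, so $\GL(W')$ acts by $\sigma^c$.
For the universal twist $\boldsymbol{\sigma}$, regarded as a representation of $W_E$, the functor
$Y\mapsto\boldsymbol{\sigma}\otimes_ZR\Gamma(W_E,\boldsymbol{\sigma}^\vee\otimes Y)[1]$ is the projection onto the block.
Thus the two complexes are obtained by applying $\langle\ \rangle$ to the fiber of $\mathsf{N}$ on $K_1(1-j)[-j]$.
They are glued by the Chern class of the torsor. This acts on cohomology as $\xi$, since the supercuspidal part of
$\mathsf{L}$ lies in one degree. The resulting square gives the filtration of $R$.
\end{proof}

\section{The supercuspidal case}\label{sec:cusp}
Let $\rho$ be a supercuspidal representation of $J$. The center of $J$ is compact, so $K[\rho]=K\otimes_J\rho$ is the
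multiplicity space of $\rho^\vee$ in $K$. It has cohomology of finite length (\cite{FS}, \cite{HKW}).
Let $K[\rho]_\sigma$ be the complex of $G$-representations giving the multiplicity of a letter $\sigma$.
It is obtained by taking the generalized eigenspace of the center of $W_E$ and applying a primitive idempotent of the inertia group.

\begin{lem}\label{lem:hecke}
\begin{enumerate}
\item If $\pi$ occurs in $K[\rho]_\sigma$, then $\lambda(\pi)=\lambda(\rho)$ and $\sigma\subset\lambda(\rho)$.
\item If $\sigma$ has multiplicity one in $\lambda(\rho)$, then $R\mathrm{End}_G(K[\rho]_\sigma)=\overline{\Q}_\ell$.
\item If $\pi$ has rank $n$ and Aubert dual $\hat\pi$, then $\pi$ has the same multiplicity in $H^i(K[\rho]_\sigma)$
as $\hat\pi$ has in $H^{n-i}(K[\rho]_{\sigma^*})$.
\end{enumerate}
\end{lem}

\begin{proof}
Extend $\rho$ by zero to a sheaf on $\mathrm{Bun}_G$, and apply the Hecke operator $T$ of the standard representation.
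The stalk at $V\otimes\OO$ is $K[\rho]$ (\cite[\S IX.3]{FS}). That our conventions give the standard representation,
and not its dual, can be checked on the determinant by Lubin-Tate theory.

The other stalks vanish, by Boyer's trick (cf.\ \cite{GI}). Indeed, let $\E\dashrightarrow V'\otimes\OO$ be a modification
with $\E$ not semistable. The positive part of $\E$ is isotropic, and the corresponding subbundle of $V'\otimes\OO$ has degree at least $0$.
So it is $W'\otimes\OO$ for a rational subspace $W'$, and $L\subset W'_z$.
Then $U'$ fixes $L$ and acts through the connected group of automorphisms of $\E$ that are trivial on
the Harder-Narasimhan quotients. The space of such modifications thus has parabolically induced cohomology for $J$.

Now i) follows from the spectral action (\cite[Chapter X]{FS}), since the Fargues-Scholze parameter is $\lambda$ by \cite{DHKZ}.
In an \'etale neighborhood of $\lambda(\rho)$, the tautological bundle splits according to the letters of $\lambda(\rho)$.
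In the situation of ii), the multiplicity bundle of $\sigma$ is a line bundle.
It acts by an equivalence on the sheaves supported at $\lambda(\rho)$, which gives ii).

Finally, $T$ commutes with Bernstein-Zelevinsky duality (\cite[Theorem IX.2.2]{FS}; cf.\ \cite{Mi2}, \cite{Ham2}).
Hence $R\Hom_G(K[\rho],C_c^\infty(G))\cong K[\rho^\vee]$.
This duality sends $\pi\boxtimes\sigma$ to $\hat\pi^\vee\boxtimes\sigma^\vee[-n]$ (\cite{SS}),
and the second symmetry of Section \ref{sec:tower} gives iii).
\end{proof}

\begin{prop}\label{prop:cusp}
Let $\tau$ be self-dual, $\alpha=\alpha(\tau,\rho)$, and $x\in\alpha+\Z$ with $|x|<\alpha$.
Then $K[\rho]_{\tau(x)}$ is non-zero and concentrated in degree $\alpha-1-x$.
Each of its constituents $\pi$ satisfies $\alpha(\tau,\pi_c)=|\alpha-2|$.
If $\alpha=1$, it is an irreducible supercuspidal representation.
\end{prop}

\begin{proof}
The complex $I$ has no $J$-supercuspidal part. So Proposition \ref{prop:first} and Theorem \ref{thm:LT} give,
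up to semisimplification,
\begin{equation}\label{eq:hooks}
r_kH^i(K[\rho]_{\tau(x)})=\sum_{\Delta=[u,v]\ni x}h_x(\Delta)\boxtimes Q_\Delta^{\,i-(v-x)},
\end{equation}
where the $G_1$-representations $Q^j_\Delta$ do not depend on $x$.

\smallskip
\emph{Step 1: the possible segments.}
Suppose that a supercuspidal $\pi_c$ occurs in some $Q_\Delta^j$, and put $\alpha_0=\alpha(\tau,\pi_c)$.
Then $\lambda(\rho)=\lambda(\pi_c)+\Delta+\Delta^*$, that is,
\[
\mathbf{1}_\Delta(y)+\mathbf{1}_\Delta(-y)=(\alpha-|y|)_+-(\alpha_0-|y|)_+ .
\]
So either $\alpha_0=\alpha-2$ and $\Delta=\pm[2-\alpha,\alpha-1]$, or $\alpha_0=\alpha-1$ and $\Delta=\pm[\frac12,\alpha-1]$.
In the second case, \eqref{eq:hooks} provides a word that runs through $\Delta$ and ends with $\pm\frac12$.
If $\alpha>\frac32$, the flip rule then gives a word whose letters do not form a segment, contrary to \eqref{eq:hooks}.
Thus in all cases
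\[
\alpha\ge\tfrac32,\qquad\alpha_0=|\alpha-2|,\qquad\Delta=\Delta_\pm:=\pm[2-\alpha,\alpha-1].
\]
If $\alpha=1$, all constituents are therefore supercuspidal. By Lemma \ref{lem:hecke} ii) there is exactly one,
and by iii) its degree is $0$. From now on let $\alpha\ge\frac32$.

\smallskip
\emph{Step 2: the extreme letters.}
By \cite[Theorem 1.0.2]{HKW}, the Euler characteristic of $K[\rho]$ agrees on elliptic elements with
$\sum_j\dim(\phi_j)\pi_j$. Here $\phi_j$ runs over the summands of the parameter of $\rho$, and $\pi_j$ is obtained from $\rho$
by changing the character at $\phi_j$.
The elliptic pairing is the Euler-Poincar\'e pairing (\cite{SS}).
So by Theorem \ref{thm:moeglin} iii), some constituent of $K[\rho]$ has $\tau(\alpha-1)$ in its cuspidal support.
Hence one of $Q_{\Delta_\pm}$ has a supercuspidal constituent, and one of the two complexes
$Y_\pm=K[\rho]_{\tau(\pm(\alpha-1))}$ has a non-supercuspidal constituent. By Lemma \ref{lem:hecke} iii), both do.

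The complex $Y_+$ is indecomposable by Lemma \ref{lem:hecke} ii). So none of its constituents is supercuspidal, and
their only word is $(\alpha-1,\alpha-2,\dots,2-\alpha)$. By Casselman's criterion they are square-integrable.
There are no higher Ext groups between such representations (\cite{Me}).
Therefore $Y_+=\delta[-i_0]$ with $\delta$ irreducible, and $Y_-=\hat\delta[-(2\alpha-2-i_0)]$.
By \eqref{eq:hooks}, the supercuspidal parts of $Q_{\Delta_+}$ and $Q_{\Delta_-}$ lie in degrees $i_0$ and $1-i_0$.

\smallskip
\emph{Step 3: $i_0=0$.}
Let $\alpha\ge2$. The word $(2-\alpha,3-\alpha,\dots,\alpha-1)$ occurs in degree $i_0+2\alpha-3$.
Its flip has the letters of $\Delta_-$, and so occurs only in degree $(1-i_0)+2\alpha-4$. Hence $i_0=0$.

Let $\alpha=\frac32$. Add $\dim\tau$ hyperbolic planes to $V$ and $V'$, and apply Proposition \ref{prop:second} to the larger tower,
so that $K$ plays the role of $K_1$. Take the part belonging to $\rho^\vee$ and to the letter $\tau(\frac12)$ of $W_E$.
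Then $X$ is concentrated in degree $i_0$. The complex $R$ has the constituent $\hat\delta$ in degree $1-i_0$,
as its other constituents are $\delta\ne\hat\delta$.
If $i_0\ne0$, then $r'_kH^{1-i_0}(C)=H^{1-i_0}\langle R\rangle$ is non-zero and involves only the letter $\tau^c(\frac12)$.
This contradicts the flip rule for the core $\rho^\vee$.

By \eqref{eq:hooks}, the proposition now holds for the non-supercuspidal constituents, and these exist for every $x$.

\smallskip
\emph{Step 4: there is no supercuspidal constituent.}
Suppose that a supercuspidal $\pi$ occurs in some $K[\rho]_{\tau(x)}$. Let $x_-\le x_+$ be the least and the greatest such $x$.
By Step 2, $|x_\pm|<\alpha-1$. In the larger tower, take the part belonging to $\pi\boxtimes\rho^\vee$.
Now $X$ vanishes, since it is induced for $G$. For $y=x_\pm\pm1$, the $\tau(y)$-part of $R$ is non-zero,
because only one graded piece contributes. As in Step 3, the flip rule forces $y\in\{0,\pm\alpha\}$.
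So $x_+=-1$ and $x_-=1$, which is absurd.
\end{proof}

\section{Induction on the dimension}\label{sec:induction}
\begin{defn}
An \emph{occurrence} is a quadruple $(\pi,\rho,\sigma,i)$ such that $\pi\boxtimes\rho\boxtimes\sigma$ is an irreducible
subquotient of $H^i(K)$ for some $V$. If $\sigma=\tau(x)$ with $\tau$ self-dual and $x$ real, its \emph{height} is $h=i+1+x$,
and we put $\alpha=\alpha(\tau,\pi_c)$ and $\alpha'=\alpha(\tau^c,\rho_c)$.
An occurrence is \emph{minimal} if there is no occurrence $(\pi_1,\rho_1,\sigma,i)$ with the same cores and
$\lambda(\pi_1)\subsetneq\lambda(\pi)$.
\end{defn}

The integers in Theorem \ref{thm:intro} are $a=h+x$ and $b=h-x$.
The three kinds of graded pieces of $R$ raise the height by one, and change $x$ by $0$, $1$ and $-1$.
The next proposition contains parts i) and ii) of that theorem, in view of Theorem \ref{thm:moeglin} i).

\begin{prop}\label{prop:shape}
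For every occurrence we have $\lambda(\rho)=\lambda(\pi)^\vee$, and $\sigma=\tau(x)$ with $\tau$ self-dual,
$x\in\alpha+\Z=\alpha'+\Z$ and $|x|<h$.
If $\alpha=\alpha'$, then $\alpha=1$, the quadruple $(\pi_c,\rho_c,\tau,0)$ is an occurrence,
and $h-1$ is at most the rank of $\pi$.
\end{prop}

\begin{proof}
We use induction on $N$. If $\pi$ or $\rho$ is supercuspidal, apply Lemma \ref{lem:hecke} and Proposition \ref{prop:cusp},
exchanging $V$ and $V'$ if necessary.

Otherwise choose a constituent $\sigma'\boxtimes\pi_1$ of a Jacquet module of $\pi$, with $\sigma'$ a letter.
Then $\sigma'\boxtimes\pi_1\boxtimes\rho\boxtimes\sigma$ is a subquotient of $H^i(I)$ or of $H^i(C)$.
In the first case there is an occurrence $(\pi_1,\rho_1,\sigma,i)$ such that $\rho$ is a constituent of
$\sigma'^\vee\rtimes\rho_1$, and we are done by induction.
In the second case $\sigma'=\sigma$. By symmetry we may also assume that a Jacquet module of $\rho$ has a constituent
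$\sigma^c\boxtimes\rho_1$.

Now apply Proposition \ref{prop:second}. If the resulting constituent comes from $\langle R\rangle$,
then $\pi_1\boxtimes\rho_1$ occurs with $(\sigma,i-1)$, $(\sigma(-1),i)$ or $(\sigma(1),i-2)$.
If it comes from $X$, we get a constituent of $H^i(C_1)$. By Proposition \ref{prop:first} for $\M_1$,
this gives an occurrence with $(\sigma,i)$ or $(\sigma,i-1)$ in a smaller tower.
In each case the cores are unchanged, dual letters are removed from the two infinitesimal characters,
and the assertions follow from those for the smaller tower.
\end{proof}

The first case of this proof also gives the following.

\begin{lem}\label{lem:remove}
Let $(\pi,\rho,\sigma,i)$ be an occurrence, and $\sigma'\boxtimes\pi_1$ a constituent of a Jacquet module of $\pi$
with a letter $\sigma'\ne\sigma$. Then there is an occurrence $(\pi_1,\rho_1,\sigma,i)$ with the same cores.
\end{lem}

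By Frobenius reciprocity, Proposition \ref{prop:first} gives for each $k$ a map
\begin{equation}\label{eq:rankmap}
H^i(K)\longrightarrow\Ind_P^G\bigl(H^i(I)_{\mathrm{cusp}}\bigr),
\end{equation}
where the subscript denotes the $\GL(W)$-supercuspidal part. Let $H^i(K)^0$ be the intersection of the kernels.

\begin{lem}\label{lem:minimal}
\begin{enumerate}
\item Each Bernstein component of $H^i(K)^0$ has finite length. For each of its constituents
$\pi\boxtimes\rho\boxtimes\sigma$, the representation $\pi$ is supercuspidal or $\sigma$-rigid.
\item In a minimal occurrence, $\pi$ is supercuspidal or $\sigma$-rigid, and $\rho$ is supercuspidal or $\sigma^c$-rigid.
The localization of $H^i(K)$ at the corresponding maximal ideal of the center has finite length.
\end{enumerate}
\end{lem}

\begin{proof}
i) The $\GL(W)$-supercuspidal part of $r_kH^i(K)^0$ is a subquotient of $H^i(C)$.
On it the centers of $\GL(W)$ and $W_E$ act in the same way, which gives the second assertion.
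By Propositions \ref{prop:shape} and \ref{prop:rigid} i), the support of a Bernstein component is then countable.
As the component is finitely generated, it has finite length.

ii) By minimality, the targets of \eqref{eq:rankmap} vanish after localization. So i) applies, and we use symmetry for $\rho$.
\end{proof}

\section{The components with $\alpha=\alpha'=1$}\label{sec:depth}
In this section we fix $\tau$ and cores $\pi_c$, $\rho_c$ with $\alpha=\alpha'=1$ such that $(\pi_c,\rho_c,\tau,0)$ occurs.
Consider the Bernstein component of $G\times J$ with these cores and $n$ letters that are unramified twists of $\tau$, respectively $\tau^c$.
By Proposition \ref{prop:shape}, the center of $W_E$ acts on it with finite support.
Let $K^n_x$ be the summand of $K$ belonging to this component and to $\tau(x)$.
Define $C^n_x$, $I^n_x$, $R^n_x$ and $X^n_x$ in the same way, with $k=\dim\tau$.
We say that their cohomology in degree $i$ has height $i+1+x$.
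By Proposition \ref{prop:cusp}, $K^0_0=\pi_c\boxtimes\rho_c\boxtimes\tau$, and $K^0_x=0$ for $x\neq0$.

\subsection{Small rank}
\begin{lem}\label{lem:ranktwo}
We have $H^2(K^2_0)=0$.
\end{lem}

\begin{proof}
In rank one we have $X=0$, so $r'_kC^1_x=\langle R^1_x\rangle$ has height $2$.
For $y=\pm1$ it follows that $K^1_y$ is irreducible of height $2$, with the word $(y)$ on both sides.
The complex $K^1_0$ lies in degree $0$: an occurrence in degree $1$ would be minimal with the word $(0)$,
contrary to Lemma \ref{lem:small} i). The other $K_x^1$ vanish.

Let $y=\pm1$. The complex $X^2_y$ has height $2$. So the cohomology of $r'_kC^2_y$ of height $3$ is the cokernel of a map
from the cohomology of $X^2_y$ to the cohomology $Y$ of $\langle R^2_y\rangle$ of height $3$.
The constituents of $Y$ come from the two pieces $K^1_y[-1]$, and their only word for $J$ is $(y,y)$.
By Lemma \ref{lem:small} ii), the cokernel is zero, and $Y$ is semisimple over $G_1$.
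Since $C^1_y$ is irreducible, second adjointness shows that a quotient of $X_y^2$ of this kind has length at most one.
So the connecting map from the middle piece of $R^2_y$ to the first is non-zero.
For $y=1$ and $y=-1$, this says that
\[
\mathsf{N}\colon H^0(K^1_0)\to H^0(K^1_1)(-1)\quad\text{and}\quad\xi\colon H^0(K^1_0)\to H^2(K^1_{-1})(1)
\]
are non-zero. Their targets are irreducible and not isomorphic, so $(\xi,\mathsf{N})$ is onto their sum.
This means that $H^2(R^2_0)=0$. As $X^2_0$ lies in degree $1$ and $I^2_0$ in degree $0$, the lemma follows.
\end{proof}

\subsection{Depth}
We say that a complex has \emph{depth at least $j$} if its local cohomology at every maximal ideal of the center
vanishes in degrees below $j$. The center of a Levi subgroup is finite over that of the group.
So this property is preserved by induction and by Jacquet functors, and it can be tested after a Jacquet functor
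that is faithful on the component.

Let $\mathcal{S}$ be the center of the block of $\tau^{\boxtimes n}$, a Laurent polynomial ring in $n$ variables.
Let $\mathsf{r}$ be the Jacquet functor from $G$ to the cuspidal support, regarded as taking values in $\mathcal{S}$-modules.
Let $\mathcal{I}$ be the family of representations of $J$ over $\mathcal{S}$ whose fiber at $(\sigma_1,\dots,\sigma_n)$ is
$\sigma_1^\vee\times\dots\times\sigma_n^\vee\rtimes\rho_c$. It is projective over $\mathcal{S}$.

\begin{lem}\label{lem:depth}
\begin{enumerate}
\item The complexes $K^n_x$ and $C^n_x$ have depth at least $n-x$.
\item We have $\mathsf{r}H^0(K^n_0)\cong\mathcal{I}$ as $\mathcal{S}[J]$-modules. In particular $H^0(K_0^n)$ has depth at least $n$.
\end{enumerate}
\end{lem}

\begin{proof}
i) The case $n=0$ is clear. By induction, each of $K^{n-1}_x[-1]$, $K^{n-1}_{x-1}$ and $K^{n-1}_{x+1}[-2]$ has depth at least $n-x$.
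So do $X^n_x$ and $I^n_x$, because tensoring with a supercuspidal block of $C_c^\infty(\GL_k(E))$ raises the depth by one.
Now apply Propositions \ref{prop:second} and \ref{prop:first}.

ii) Iterating Proposition \ref{prop:first} gives a map $\mathsf{r}K^n_0\to\mathcal{I}$.
It is an isomorphism away from the $n$ divisors $\{\sigma_j=\tau\}$.
By i), at each level for $J$ the source is a complex of finite projective $\mathcal{S}$-modules in degrees at least $0$.
Hence $\mathsf{r}H^0(K^n_0)$ is reflexive and embeds in $\mathcal{I}$.
At the generic point of each divisor the fiber of $\mathcal{I}$ is irreducible, since $\tau^c\rtimes\rho_c$ is irreducible.
So every $J$-stable lattice there is a scalar multiple of $\mathcal{I}$.
By reflexivity, $\mathsf{r}H^0(K^n_0)=g\mathcal{I}$ for some $g\in\mathcal{S}$.
\end{proof}

Let $\eta=\pm1$. We say that an $\HH_n(1)$-module has \emph{type $\eta$} if it contains a non-zero vector on which
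each of the $n$ sign changes conjugate to $s_n$ acts by $\eta$.
Restriction to the Weyl group shows that $\tau(y)\rtimes M$ has type $\eta$ only if $M$ does.

\begin{prop}\label{prop:type}
Let $(\pi,\rho,\tau,i)$ be an occurrence with $i\ge1$, such that all letters of $\pi$ lie in $\tau(\Z)$.
Assume that $h\le B$ for every minimal occurrence $(\pi_1,\rho_1,\tau,j)$ with the same cores, $j\geq1$ and
$\lambda(\pi_1)\subset\lambda(\pi)$, where $B$ is as in Proposition \ref{prop:rigid}.
Then $\pi$ and $\rho$ do not both have type $\eta$.
\end{prop}

\begin{proof}
Take a counterexample of least rank $n$, and complete $K^n_0$ at the maximal ideal $\m$ of $\pi\boxtimes\rho$.
In the completed Hecke algebra, choose an idempotent $e$ that is non-zero on exactly those irreducible
$\pi'\boxtimes\rho'$ with both factors of type $\eta$.
For $j\ge1$, the choice of $n$ implies that $e$ kills the target of \eqref{eq:rankmap} in degree $j$.
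So $eH^j(K^n_0)$ has finite length, by Lemma \ref{lem:minimal} i).
The truncation triangle then gives exact sequences
\begin{equation}\label{eq:loccoh}
H^j_\m(eK^n_0)\longrightarrow eH^j(K^n_0)\longrightarrow H^{j+1}_\m\bigl(eH^0(K^n_0)\bigr)\qquad(j\ge1).
\end{equation}
By Lemma \ref{lem:depth}, we get $n\le i+1$.

Choose a minimal occurrence in degree $i$ below the given one, of rank $n_0\le n$. It is rigid, and
summing the formula of Proposition \ref{prop:rigid} ii) gives $2n_0+1=A^2+B^2$.
By assumption $n_0\le n\le i+1\le B$. As $B\ge2$, this forces $B=n_0=n=2$ and $i=1$.

All constituents of $Y=H^1(K^2_0)_\m$ are now minimal, so both of their factors are among the characters $M_\pm$
of Lemma \ref{lem:small} iii). By that lemma there are no non-split extensions between $M_+$ and $M_-$.
Our counterexample is $M_{-\eta}\boxtimes M_{-\eta}$.
As in \eqref{eq:loccoh}, $Y$ embeds in $H^2_\m(H^0(K^2_0))$.
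Apply $\mathsf{r}$ and take the vectors killed by the maximal ideal of the point $(0,-\eta)$ of $\mathcal{S}$.
These vectors in $\mathsf{r}Y$ have the same $J$-constituents as the whole generalized eigenspace,
so they contain $M_{-\eta}$ as a submodule.
By Lemma \ref{lem:depth} ii), they embed in the fiber $\tau^c\times\tau^c(\eta)\rtimes\rho_c$ of $\mathcal{I}$.
But every non-zero submodule of this fiber has the word $(0,\eta)$, by Frobenius reciprocity. This is a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}
Fix a self-dual letter $\tau$ and two cores. In this section all occurrences have these cores and a letter $\sigma=\tau(x)$.
Let $m(y)$, for $y\in\alpha+\Z$, be the multiplicity of $\tau(y)$ in $\lambda(\pi)$.
Since $S_a\otimes S_b=S_{2h-1}\oplus S_{2h-3}\oplus\dots\oplus S_{2|x|+1}$, part iii) of Theorem \ref{thm:intro} reads as follows.

\begin{thm}\label{thm:main}
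Every occurrence satisfies $m(y)\ge(h-|y|)_+-(|x|-|y|)_+$ for all $y\in\alpha+\Z$.
\end{thm}

Let $B$ be the least non-negative element of $\alpha+\Z$ such that $m(y)=0$ for $|y|\ge B$.
For rigid $\pi$ this agrees with Proposition \ref{prop:rigid}.
If $\pi$ or $\rho$ is supercuspidal, then $m(y)=(h-|y|)_+$ and $h=B$, by Proposition \ref{prop:cusp}.
It is enough to treat minimal occurrences. By Lemma \ref{lem:minimal} and Proposition \ref{prop:rigid} ii),
the theorem will therefore follow from the inequality
\begin{equation}\label{eq:goal}
h\le B .
\end{equation}

\subsection{Passing to a larger tower}
For $t\in\alpha+\Z$, let $\mathcal{C}(t)$ be the class of occurrences with $B\le t$.
Let $\mathcal{C}'(t)$ be the subclass with $m(t-1)\le1$.
Heights are bounded on each class. Indeed, only finitely many Young diagrams have all their contents in $(-t,t)$,
so $N$ is bounded on the minimal occurrences of the class.

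Call an occurrence \emph{extremal} in a class if its height is the greatest in the class,
and $N$ is least among those of that height. An extremal occurrence is minimal.
Call $y$ \emph{admissible} for it if $\lambda(\pi)+\tau(y)+\tau(-y)$ still satisfies the conditions defining the class.

\begin{lem}\label{lem:up}
Let $(\pi,\rho,\tau(x),i)$ be extremal in $\mathcal{C}(t)$ or $\mathcal{C}'(t)$, of height $h>t$.
Then $\pi$ and $\rho$ are rigid. If $y=x\pm1$ is admissible, then $\pi\boxtimes\rho\boxtimes\tau(y)$ occurs with height $h-1$.
\end{lem}

\begin{proof}
Localize $K$ at the maximal ideal of $\pi\boxtimes\rho$. For $u\in\alpha+\Z$, let $Y_u$ be the $\tau(u)$-part of the cohomology of height $h$.
There is no cohomology of greater height. Every constituent of $Y_u$ is extremal, and neither of its factors is supercuspidal, since $h>B$.
By Lemma \ref{lem:minimal}, $Y_u$ has finite length, and both factors of each constituent are rigid with first letter $u$.

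Add $k=\dim\tau$ hyperbolic planes to $V$ and $V'$, and let $\widetilde{K}$ be the complex of the larger tower.
Apply Propositions \ref{prop:first} and \ref{prop:second} to it, so that $K$ plays the role of $K_1$.
Localize also at the letter $\tau(y)$ of $W_E$, and put $j=h-y$.
Then $R$ has no cohomology above degree $j$, and $H^j(R)$ is built from subquotients of $Y_{y-1}$, $Y_y$ and $Y_{y+1}$.
The module $Y_x$ lies in the middle piece. It can lose constituents only through the connecting map from the third piece,
whose source is the $\tau(y)$-part of the cohomology of $K$ of height $h-1$.

Suppose that $\pi\boxtimes\rho$ does not occur in this source. Then it occurs in $H^j(R)$.
By the K\"unneth formula, $\Ext^1_{G\times J}$ vanishes between two irreducible representations that differ in both factors.
So $H^j(R)$ is a direct sum according to the first letter, and it has an irreducible quotient
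$\Pi=\pi''\boxtimes\rho''\boxtimes\tau(y)$ with $\pi''$ $\tau(x)$-rigid.

No word of $\pi''$ begins with $y$. By second adjointness, $R\Hom(X,\langle\Pi\rangle)=0$.
Hence the map $\langle R\rangle\to\langle\Pi\rangle[-j]$ extends to $r'_kC$, and $\langle\Pi\rangle$ is a quotient of $r'_kH^j(C)$.
By Proposition \ref{prop:first}, it is a subquotient of $r'_kr_kH^j(\widetilde{K})$ or of $r'_kH^{j-1}(I)$.
The first possibility gives an occurrence of height $h+1$ in the class, because $y$ is admissible.
The second shows that $\pi''$ is a factor of a constituent of $Y_y$, so it is $\tau(y)$-rigid. Both are contradictions.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Suppose that \eqref{eq:goal} fails. Let $t$ be least such that $\mathcal{C}(t)$ contains an occurrence of height greater than $t$.
Every such occurrence has $B=t$.

Consider an extremal occurrence of height $h>t$ in $\mathcal{C}(t)$ or $\mathcal{C}'(t)$, and assume that $m(t-1)=1$.
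Since $t>\alpha$, the core does not contribute to $m(t-1)$. So $t>1$, and each diagram of $\pi$ has exactly one box
of content $\pm(t-1)$. Either its first row ends with $t-1$, or its first column ends with $1-t$.
We claim:
\begin{itemize}
\item[$(\dagger)$] in the first case $x-1$ is not admissible, and in the second case $x+1$ is not admissible.
\end{itemize}
Indeed, suppose in the first case that $x-1$ is admissible. By Lemma \ref{lem:up},
$\pi\boxtimes\rho\boxtimes\tau(x-1)$ occurs with height $h-1$.
Some word of $\pi$ begins with $x,x+1,\dots,t-1$, and Lemma \ref{lem:remove} lets us remove these letters one by one.
We obtain an occurrence in $\mathcal{C}(t-1)$ of height $h-1>t-1$, contrary to the choice of $t$.
In the second case we remove the first column in the same way.

Now take an extremal occurrence $(\pi,\rho,\tau(x),i)$ of $\mathcal{C}(t)$, and suppose that $m(t-1)=1$.
In the first case above $x\ne1-t$, so $x-1$ is admissible. In the second case $x\ne t-1$, so $x+1$ is admissible.
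This contradicts $(\dagger)$. Hence $m(t-1)=2$. Proposition \ref{prop:rigid} iii), applied to $\pi$ and to $\rho$,
gives $\alpha=|x|=\alpha'$. By Proposition \ref{prop:shape},
\[
\alpha=\alpha'=1,\qquad x=\pm1,\qquad t\ge2 .
\]
All words of $\pi$ and $\rho$ end with $-x$, so both have type $x$ by Lemma \ref{lem:small} ii).
By Lemma \ref{lem:up} with $y=0$, the representation $\pi\boxtimes\rho\boxtimes\tau$ occurs with height $h-1\ge2$,
that is, in positive degree. This contradicts Proposition \ref{prop:type}, once we have checked its hypothesis.

So consider a minimal occurrence in $\mathcal{C}(t)$ of positive degree with $x=0$, and suppose that its height exceeds its $B$.
Then $B=t$, and $A<B$ by Proposition \ref{prop:rigid} iii). If $t=2$, then $A=1$ and the rank is $2$.
The height is at most $3$ by Proposition \ref{prop:shape}, and $3$ is excluded by Lemma \ref{lem:ranktwo}.

If $t\ge3$, then $\mathcal{C}'(t)$ contains an occurrence of height greater than $t$. Take an extremal one, with letter $\tau(x)$.
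Every $y$ with $|y|\le t-2$ is admissible.
Suppose that a diagram has first row ending with $t-1$. Then $x\ne1-t$, and $(\dagger)$ forces $x=2-t$.
As the content $1-t$ does not occur, the diagram is a single row. Since $t-1\ne\alpha$, the flip rule gives a second diagram,
whose first column ends with $1-t$. But $x+1=3-t$ is admissible, contrary to $(\dagger)$.
The case of a column is symmetric. This proves \eqref{eq:goal}, and with it Theorems \ref{thm:main} and \ref{thm:intro}.
\qed

\begin{rem}\label{rem:sharp}
\begin{enumerate}
\item Let $\tau$ be a self-dual letter and $a,b\ge1$. In the orthogonal case, assume that
$\tau\boxtimes S_a\boxtimes S_b$ is symplectic. By \cite{Moe} there are a space $V'$ and a supercuspidal $\rho$ with
$\alpha(\tau,\rho)=(a+b)/2$. Proposition \ref{prop:cusp} shows that $\tau(\frac{a-b}2)$ occurs in $H_\RZ^{d+b-1}(d/2)$,
with equality in \eqref{eq:goal}.
\item We have not proved the full converse of Theorem \ref{thm:intro}, that every infinitesimal character
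containing that of $\tau\boxtimes S_a\boxtimes S_b$ occurs in the predicted degree.
\end{enumerate}
\end{rem}

\end{document}
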